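\documentclass[a4paper,11pt,leqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\md}{\mathrm{md}}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fJ}{\mathfrak J}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\begin{document}

\title{\textbf{Small representations of braid groups}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent Let $n\geq 56$, and let $B_n$ be the braid group on $n$ strands. We classify the irreducible complex representations of $B_n$ of dimension at most $n(n-1)/2$, and more generally up to a bound of the form $n^2-O(n^{3/2})$. Each of them is monomial or comes from the Burau, Jones or Lawrence--Krammer representation. In particular, the first dimension after $n$ in which $B_n$ acts irreducibly is $(n^2-5n+2)/2$, and the minimum dimension of a faithful representation lies between $n(n-3)/2$ and $n(n-1)/2$.
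\end{abstract}

\setcounter{section}{-1}

\section{Introduction and statement of results}

For most of the last century, the candidate for a faithful linear representation of the braid group $B_n$ was the Burau representation, of dimension $n-1$. It is now known to be unfaithful for $n\geq5$ (see \cite{Big1}). Linearity was eventually established by Bigelow \cite{Big2} and Krammer \cite{Kra}, by means of a much larger representation, of dimension $n(n-1)/2$, due to Lawrence \cite{Law}. It is natural to ask whether this jump in size is necessary.

\smallskip
\emph{What is the minimum dimension $\md(B_n)$ of a faithful complex representation of $B_n$, and which irreducible representations occur before that of Lawrence and Krammer?}

\smallskip
Formanek \cite{For} classified the irreducible representations of dimension at most $n-1$. Dimension $n$ was treated in \cite{Sys1,FLSV}, and Sysoeva \cite{Sys2} showed that dimension $n+1$ does not occur for $n\geq10$. Larsen and Rowell \cite{LR} dealt with unitary representations of dimension linear in $n$. All the classification results known to us, and all the lower bounds for $\md(B_n)$, stay within a linear range. For minimum dimensions in other families of groups, see \cite{But}, and see \cite{Bre} for a quadratic lower bound for mapping class groups in terms of the genus.

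Our first result shows that the Lawrence--Krammer representation is optimal to within $n$.

\begin{theorem}\label{faithful}
For $n\geq56$,
\[
\frac{n(n-3)}2\ \leq\ \md(B_n)\ \leq\ \frac{n(n-1)}2\,.
\]
\end{theorem}

We do not determine the exact value. The lower bound is the dimension of the Jones representation \cite{Jon} attached to the partition $(n-2,2)$. Any improvement of it would show that this representation is unfaithful, which to our knowledge is an open problem.

\medskip
The theorem comes from a complete answer to the second half of the question. Write $s_1,\dots,s_{n-1}$ for the standard generators. To \emph{twist} a representation is to multiply all the $s_i$ by the same nonzero scalar. We need the following modules, whose parameters lie in $\C^*$ and whose definitions are recalled in Section~\ref{modules}: the irreducible Burau module $D(q)$; the monomial modules $T(u)$ and $M(u,\tau)$, of dimensions $n$ and $n(n-1)/2$; the irreducible Jones module $L(q)$ attached to $(n-2,2)$; and the Lawrence--Krammer module $K(q,t)$. Set
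\[
b_n=\max\bigl\{\,k(k-1)(\lfloor n/k\rfloor-2)^2 \;\bigm|\; k\in\Z,\ 4\leq k\leq n/7\,\bigr\}.
\]
Then $b_n<n^2$. The choice $k=4$ gives $b_n>n(n-1)/2$ for $n\geq56$, and the choice $k=\lfloor\sqrt n\rfloor$ gives $b_n=n^2-O(n^{3/2})$. The main result is the following.

\begin{theorem}\label{main}
Let $n\geq56$. Every irreducible complex representation of $B_n$ of dimension less than $b_n$ is a twist of one of the following.
\begin{enumerate}
\item The trivial module, $D(q)$, or $T(u)$ with $u\neq1$.
\item $L(q)$, or $\Lambda^2D(q)$ with $q\neq-1$.
\item An irreducible quotient of $K(q,t)$ of dimension at least $n(n-3)/2$.
\item $M(u,\tau)$ with $u\neq1$.
\end{enumerate}
\end{theorem}

The range is asymptotically best possible. Indeed, inducing a generic character from the stabilizer of an ordered pair of strands gives an irreducible module of dimension $n(n-1)$.

\begin{corollary}\label{dims}
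Let $n\geq56$. Up to twisting, the irreducible representations of $B_n$ of dimension greater than $n$ and less than $n(n-3)/2$ are exactly the following.
\[
\begin{array}{lll}
\text{module}&\text{condition}&\text{dimension}\\ \hline
L(q)& q^{n-2}=1,\ q\neq\pm1&(n^2-5n+2)/2\\
L(-1)& n\text{ even}&(n^2-5n+4)/2\\
\Lambda^2D(q)& q^{n}=1,\ q\neq\pm1&(n^2-5n+6)/2\\
L(q)& q^{n-1}=1,\ q\neq\pm1&(n^2-3n-2)/2
\end{array}
\]
There is no irreducible representation of dimension $d$ with $n(n-1)/2<d<b_n$.
\end{corollary}

\noindent\textbf{Remark.} The number $(n^2-5n+2)/2$ also occurs in James's work \cite{Jam} on small modular representations of symmetric groups. Here, by contrast, no relation on $s_1$ is given in advance, and finding one is the main task.

\medskip
Our strategy is a linear version of the one by which Berrick, Gebhardt and Paris \cite{BGP} found the subgroups of smallest index in mapping class groups. They let a large perfect subgroup commuting with a Dehn twist act on the cycles of that twist. There is too little room for this action to be complicated, so the twist satisfies a short relation, and the representation factors through a known group. We play commuting braid subgroups against one another in the same way, with composition factors in place of cycles. The outcome is that, after twisting,
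\[
(s_1-1)(s_3-1)(s_5-1)=0\,,
\]
and that $(s_1-1)(s_3-1)$ has rank $0$, $1$ or $4$. The representation can be reconstructed from this information. The use of the images of the operators $s_i-1$, and of the identity (\ref{Z}) below, goes back to \cite{For,Sys1}.

\medskip
Part I collects facts on arcs (Section~\ref{arcs}) and on the modules above (Section~\ref{modules}), and treats the case of rank $0$ (Section~\ref{levelone}). Part II begins with the reduction just described (Section~\ref{reduction}). Rank $4$ is handled in Section~\ref{monomial}, and rank $1$ in Sections~\ref{hecke} and~\ref{LK}. Theorem~\ref{faithful} is deduced in Section~\ref{kernels}. All modules are complex and finite-dimensional.

\part{Preliminaries}

\section{Arcs and half-twists}\label{arcs}

We view $B_n$ as the mapping class group of a disk with punctures $1,\dots,n$ on the real axis. An \emph{arc} joins two distinct punctures, and $s_\alpha$ is the half-twist along the arc $\alpha$. Disjoint arcs have no common endpoint. Two arcs are \emph{adjacent} if they meet only in one endpoint. A \emph{chain} is a sequence of arcs whose union is an embedded path.

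For $i<j$, let $\alpha_{ij}$ be the arc from $i$ to $j$ in the upper half-plane. The \emph{standard arc} $\alpha_{i,i+1}$ is denoted simply by $i$. Signs are chosen so that
\begin{equation}\label{move}
s_i\alpha_{ji}=\alpha_{j,i+1}\,,\qquad s_i\alpha_{ik}=\alpha_{i+1,k}\qquad(j<i<i+1<k).
\end{equation}
We put
\[
X_\alpha=s_\alpha-1\,,\qquad \delta_i=s_i-s_{i+1}\,.
\]
Any two families of pairwise disjoint chains with the same lengths are carried to one another by a braid. The same holds for disjoint disks with the same numbers of punctures. Thus an identity proved for one such family holds for all of them, and we use this without comment. The braid relation can be written
\begin{equation}\label{Z}
Z:=X_1+X_1^2+X_1X_2X_1=X_2+X_2^2+X_2X_1X_2\,.
\end{equation}

\begin{lemma}\label{slide}
Let $C$ be a union of standard arcs, and let $P$ be an operator on a $B_n$-module. Suppose that $(s_\beta-s_{\beta'})P=0$ whenever $\beta,\beta'$ are adjacent arcs disjoint from $C$. Then $s_cP$ is the same for all standard arcs $c$ disjoint from $C$.
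\end{lemma}

\noindent\textbf{Proof.} The upper arcs joining consecutive punctures outside $C$ form a chain. It is disjoint from $C$ and contains every such $c$. \qed

\bigskip
Let $G_\alpha$ be the stabilizer of the arc $\alpha$. Let $N_\alpha$ be the subgroup generated by the half-twists along all arcs disjoint from $\alpha$. A \emph{cycle around} $\alpha$ consists of $n-2$ arcs that form a simple closed curve enclosing $\alpha$ and passing through all the other punctures.

\begin{lemma}\label{stab}
Let $n\geq5$.
\begin{enumerate}
\item $N_\alpha$ is generated by the half-twists along any one cycle around $\alpha$.
\item Let $(\beta,\alpha,\gamma)$ be a chain, and let $H$ be the stabilizer of $\{\beta,\gamma\}$ in $G_\alpha$. Then $G_\alpha=N_\alpha H$.
\end{enumerate}
\end{lemma}

\noindent\textbf{Proof.} The group $G_\alpha$ is the direct product of $\langle s_\alpha\rangle$ and the $(n-2)$-strand braid group of an annulus (see \cite{FRZ}). In the latter, the half-twists along a cycle generate a normal subgroup with infinite cyclic quotient, measured by the total winding number \cite{KP}. All arcs disjoint from $\alpha$ are equivalent under $G_\alpha$, so (1) follows.

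We also get $G_\alpha/N_\alpha\cong\Z^2$. The first coordinate is the algebraic number of crossings between the two strands of $\alpha$. The second is one quarter of the algebraic number of crossings of these two strands with the others. Take $(\beta,\alpha,\gamma)=(1,2,3)$. The half-twist of the first four strands has coordinates $(1,1)$, and the braid in which the fifth strand encircles the first four has coordinates $(0,1)$. Both lie in $H$, which proves (2). \qed

\section{The small modules}\label{modules}

\textbf{Burau modules.} Let $U(q)$ have basis $\varepsilon_1,\dots,\varepsilon_n$, with
\[
s_i\varepsilon_i=\varepsilon_{i+1}\,,\qquad s_i\varepsilon_{i+1}=q\varepsilon_i+(1-q)\varepsilon_{i+1}\,.
\]
Here and below, basis vectors that are not mentioned are fixed. The vectors $v_i=\varepsilon_{i+1}-\varepsilon_i$ satisfy
\begin{equation}\label{burau}
X_iv_i=-(1+q)v_i\,,\quad X_{i+1}v_i=v_{i+1}\,,\quad X_iv_{i+1}=qv_i\,,\quad X_jv_i=0\ \ (|i-j|\geq2).
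\end{equation}
Their span has a unique irreducible quotient $D(q)$. Its dimension is $n-2$ if $q^n=1\neq q$, and $n-1$ otherwise. The other composition factors of $U(q)$ are trivial. On $D(q)$, the operator $X_i$ has rank one, and $Z=0$.

\medskip
\textbf{Monomial modules.} The module $T(u)$ of Tong, Yang and Ma \cite{TYM} has basis $\varepsilon_1,\dots,\varepsilon_n$, with $s_i\varepsilon_i=\varepsilon_{i+1}$ and $s_i\varepsilon_{i+1}=u\varepsilon_i$. It is induced from the character $(u,1,\dots,1)$ of the stabilizer $\langle s_1^2,s_2,\dots,s_{n-1}\rangle$ of the first puncture. Likewise, $M(u,\tau)$ is induced from the character $(\tau,u,1,\dots,1)$ of the stabilizer $\langle s_1,s_2^2,s_3,\dots,s_{n-1}\rangle$ of $\{1,2\}$. Pure braids act diagonally on both modules. For $u\neq1$ and $n\geq5$ they act by pairwise distinct characters, so both modules are irreducible.

\medskip
\textbf{Jones modules.} The Temperley--Lieb algebra is the quotient of $\C B_n$ by the relations $(s_1-1)(s_1+q)=0$ and $Z=0$. We quote the following; see \cite{RSA}.

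\begin{theorem}\label{TL}
Let $n\geq6$. The Temperley--Lieb algebra has a unique irreducible module $L(q)$ on which $X_1X_3\neq0$ and $X_1X_3X_5=0$. It is the quotient of the standard module with two cups, of dimension $n(n-3)/2$, by its radical. The radical is isomorphic to $D(q)$ if $q^{n-2}=1\neq q$. It is one-dimensional if $q^{n-1}=1$ and $q\neq\pm1$. In all other cases it is zero.
\end{theorem}

\textbf{Lawrence--Krammer modules.} Put $\tau=-tq^2$. The module $K(q,t)$ has basis $e_{ij}$, $i<j$. For $j<i<i+1<k$, the action is given by $s_ie_{i,i+1}=\tau e_{i,i+1}$ and
\begin{equation}\label{lk}
\begin{aligned}
s_ie_{ik}&=e_{i+1,k}\,,& s_ie_{i+1,k}&=qe_{ik}+(1-q)e_{i+1,k}+c\,e_{i,i+1}\,,\\
s_ie_{ji}&=e_{j,i+1}\,,& s_ie_{j,i+1}&=qe_{ji}+(1-q)e_{j,i+1}+c'e_{i,i+1}\,,
\end{aligned}
\end{equation}
where $c=q(q-1)$ and $c'=\tau(q-1)/q$. It is faithful if $q$ and $t$ are algebraically independent \cite{Big2,Kra}.

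\medskip
Part (2) of the next lemma is a variant of Steinberg's theorem on exterior powers of reflection representations.

\begin{lemma}\label{wedge}
Let $n\geq5$ and $j\leq3$.
\begin{enumerate}
\item $(s_1-1)(s_1+q)$ vanishes on $\Lambda^jU(q)$.
\item If $q\neq-1$, then $\Lambda^jD(q)$ is irreducible.
\item If $q=-1$, then $Z$ vanishes on $\Lambda^jD(q)$.
\end{enumerate}
\end{lemma}

\noindent\textbf{Proof.} As $X_i$ has rank one, $s_i-1$ acts on an exterior power as the derivation induced by $X_i$. The square of this derivation is $-(1+q)$ times itself, whence (1).

For (2), it suffices to show that the $X_i$ generate the Lie algebra $\mathfrak{gl}(D(q))$. Write $X_i=v_i\otimes f_i$ and $E_{ij}=v_i\otimes f_j$. The $E_{ij}$ span $\mathfrak{gl}(D(q))$. By (\ref{burau}),
\[
[E_{11},E_{22}]=qE_{12}-E_{21}\,,\qquad [E_{11},qE_{12}-E_{21}]=-(1+q)(qE_{12}+E_{21})-2qE_{11}\,.
\]
So we obtain $E_{12}$ and $E_{21}$, and likewise all $E_{i,i+1}$ and $E_{i+1,i}$. For $i<j$ we have $[E_{ij},E_{j+1,j+1}]=qE_{i,j+1}$ and $[E_{j+1,j+1},E_{ji}]=E_{j+1,i}$, which gives the rest.

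For (3), observe that $D(-1)$, as a $B_3$-module, is the direct sum of $\langle v_1,v_2\rangle$ and trivial modules, and that $\Lambda^2\langle v_1,v_2\rangle$ is trivial. Hence $\Lambda^jD(-1)$ is a sum of copies of $\langle v_1,v_2\rangle$ and of trivial modules. \qed

\medskip
We also rely on the following two classical results.

\begin{theorem}\label{classical}
\begin{enumerate}
\item \emph{(Gorin and Lin \cite{GL})} For $m\geq5$, the commutator subgroup of $B_m$ is perfect.
\item \emph{(Formanek \cite{For})} For $m\geq7$, an irreducible $B_m$-module has dimension $1$ or at least $m-2$.
\end{enumerate}
\end{theorem}

\section{The case $X_1X_3=0$}\label{levelone}

The arguments of this section are close to those of \cite{For,Sys1}.

\begin{proposition}\label{one}
Let $m\geq5$, and let $V$ be an irreducible $B_m$-module on which $X_1X_3=0$. Then $V$ is trivial, or $V\cong D(q)$, or $V\cong T(u)$ with $u\neq1$.
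\end{proposition}

\noindent\textbf{Proof.} Assume that $X_1\neq0$. By hypothesis, $X_\alpha V$ is fixed by $s_\beta$ whenever $\alpha$ and $\beta$ are disjoint.

Suppose first that $Z=0$. Then $X_iX_{i\pm1}v=-s_iv$ for all $v\in X_iV$. Choose an eigenvector $v_1\in X_1V$ of $s_1$, call its eigenvalue $-q$, and define $v_{i+1}=X_{i+1}v_i$. If $s_iv_i=-qv_i$, then $X_iv_{i+1}=qv_i$, and so
\[
-s_{i+1}v_{i+1}=X_{i+1}X_iv_{i+1}=qv_{i+1}\,.
\]
By induction the relations (\ref{burau}) hold, and therefore $V\cong D(q)$.

Now suppose that $Z\neq0$. Then $I=X_1V\cap X_2V$ is nonzero by (\ref{Z}). Let $F=X_1V\cap\ker X_2$. If $w=X_1v\in F$, then $s_1w=Zv\in I$. Conversely, let $w\in I$. Then $s_1w$ lies in $X_1V\cap X_\alpha V$, where $\alpha$ is the lower arc from $1$ to $3$. This arc is disjoint from $\alpha_{24}$. Hence $s_1w$ is fixed by $s_3$ and by $s_3s_2s_3^{-1}$, and so $s_1w\in F$.

Thus $F$ is nonzero and invariant under $s_1^2$, and it is fixed by $s_2,\dots,s_{m-1}$. An eigenvector of $s_1^2$ in $F$ exhibits $V$ as a quotient of some $T(u)$. If $u=1$, then $T(u)=U(1)$ and $V\cong D(1)$. \qed

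\part{The classification}

We now prove Theorem~\ref{main}.
\begin{itemize}
\item \emph{Until the end of Section~\ref{LK}, we assume that $n\geq56$ and that $V$ is an irreducible $B_n$-module with $1<\dim V<b_n$.}
\end{itemize}
We fix an integer $k$ realizing the maximum in the definition of $b_n$, and set $h=\lfloor n/k\rfloor$. Thus
\[
k\geq4\,,\qquad h\geq7\,,\qquad \dim V<k(k-1)(h-2)^2<n^2\,.
\]

\section{Reduction to the case $X_1X_3X_5=0$}\label{reduction}

For disjoint arcs $\alpha$ and $\beta$, write $J_{\alpha\beta}=X_\alpha X_\beta V$. A \emph{block} is a disk $A$ containing at least five punctures, and $B_A\leq B_n$ is its braid group. This section is devoted to the following statement.

\begin{theorem}\label{red}
After twisting $V$, either $X_1X_3=0$, or all of the following hold.
\begin{enumerate}
\item $X_1X_3\neq0$ and $X_1X_3X_5=0$.
\item Let $A,A'$ be disjoint blocks with $h$ punctures. There are a $(B_A\times B_{A'})$-submodule $W$ of $V$ and an epimorphism $W\to S\otimes S$. Here $S$ is the $B_h$-module $D(q)$, or the $B_h$-module $T(u)$ with $u\neq1$.
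\item For all arcs $\alpha\subset A$ and $\beta\subset A'$, the space $J_{\alpha\beta}$ lies in $W$, and it is mapped isomorphically onto $X_\alpha S\otimes X_\beta S$.
\end{enumerate}
\end{theorem}

We first show that the product of three differences $\delta_i$ with disjoint supports vanishes. We then replace the $\delta_i$ by the $X_i$, and finally compute $J_{\alpha\beta}$.

\subsection{Counting composition factors}

For a block $A$, let $\fb_A$ be the augmentation ideal of $\C B_A$. Let $\fa_A\subset\fb_A$ be the kernel of the map from $\C B_A$ to the group algebra of the abelianization. By Theorem~\ref{classical}\,(1), $\fa_A^2=\fa_A$. Call an irreducible module \emph{large} if it has dimension greater than one. An irreducible $B_A$-module is large if and only if $\fa_A$ does not annihilate it.

Let $A_1,\dots,A_r$ be disjoint blocks. The ideal $\fa_{A_1}\cdots\fa_{A_r}$ is idempotent. Therefore it annihilates a module for $B_{A_1}\times\dots\times B_{A_r}$ if and only if there is no composition factor $S_1\otimes\dots\otimes S_r$ with all the $S_i$ large.

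\begin{lemma}\label{three}
$\delta_1\delta_4\delta_7=0$ on $V$.
\end{lemma}

\noindent\textbf{Proof.} Otherwise $\fa_{A_1}\fa_{A_2}\fa_{A_3}V\neq0$ for three disjoint blocks with $\lfloor n/3\rfloor$ punctures each. Theorem~\ref{classical}\,(2) then gives $\dim V\geq(\lfloor n/3\rfloor-2)^3\geq(2n/7)^3>n^2$. \qed

\bigskip
Let $A=\{1,\dots,h\}$ and $A'=\{2h+1,\dots,3h\}$, regarded as round disks, and set
\[
\fJ=\fa_A\fa_{A'}\,,\qquad W=\fJ V\,.
\]

\begin{lemma}\label{top}
Suppose that $\delta_1\delta_4\neq0$ on $V$. Then the $(B_A\times B_{A'})$-module $W$ has a unique maximal submodule $W'$. We have $\fJ W'=0$ and $W/W'\cong S\otimes S$ with $S$ large. Moreover, after twisting $V$, we have $\delta_1\delta_4X_7=0$.
\end{lemma}

\noindent\textbf{Proof.} Let $\mu$ be the number of composition factors $S\otimes S'$ of $V$, counted with multiplicity, in which both $S$ and $S'$ are large. By hypothesis $\mu\geq1$. Restrict $V$ to the product of the braid groups of $k$ disjoint blocks with $h$ punctures. By Lemma~\ref{three}, no composition factor is large on three blocks. So, for each pair of blocks, there are $\mu$ factors that are large on exactly that pair. Hence
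\[
\dim V\geq\mu\binom k2(h-2)^2,
\]
and $\mu=1$. Since some braid interchanges $A$ and $A'$, we have $S'\cong S$.

As $W=\fJ W$, every irreducible quotient of $W$ is $S\otimes S$. This factor occurs only once, so there is a unique maximal submodule $W'$. It does not involve $S\otimes S$, whence $\fJ W'=0$.

The generator $s_{h+1}$ commutes with $B_A\times B_{A'}$. It therefore acts on $W/W'$ by a scalar, which we make equal to $1$ by twisting. Then $X_{h+1}W=\fJ X_{h+1}W\subset\fJ W'=0$. This gives the last assertion. \qed

\subsection{From differences to half-twists}

\begin{lemma}\label{descent}
\begin{enumerate}
\item If $\delta_1\delta_4=0$, then $X_1X_3=0$ after twisting $V$.
\item If $\delta_1\delta_4\neq0$ and $\delta_1\delta_4X_7=0$, then $X_1X_3X_5=0$.
\end{enumerate}
\end{lemma}

\noindent\textbf{Proof.} Put $r=1$ in case (1) and $r=2$ in case (2). Since $\dim V>1$, we have $\delta_1\neq0$. In case (1), twist $V$ so that $s_4$ has the eigenvalue $1$ on $\delta_1V$. For $1\leq i\leq n-2$, let
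\[
P_i=X_{c_1}\cdots X_{c_r}\delta_i\,,
\]
where $c_1,\dots,c_r$ are standard arcs, disjoint from each other and from the chain $(i,i+1)$. By the hypothesis and Lemma~\ref{slide}, we may change the $c_l$ one at a time without changing $P_i$. As $n$ is large, $P_i$ is independent of their choice.

\medskip\noindent\textbf{Claim.} \emph{$Q=\sum_iP_iV$ is a proper submodule of $V$.}

\medskip
Choosing the $c_l$ disjoint from the chain $(j,j+1)$ as well, we see that $\delta_jP_iV\subset P_jV$. Some generator $s_c$ commutes with $P_i$, and every $s_j$ differs from $s_c$ by a linear combination of the $\delta_l$. So $Q$ is a submodule. In case (1), $\delta_1Q\subset P_1V=X_4\delta_1V\neq\delta_1V$. In case (2), $\delta_1\delta_4Q=0$, since we may take the $c_l$ far from the first six punctures. In both cases $Q\neq V$.

\medskip
It follows that $P_i=0$. By Lemma~\ref{slide} again, the product $X_{c_1}\cdots X_{c_{r+1}}$ is now the same for all families of $r+1$ disjoint standard arcs. It commutes with every generator, so it is a scalar. It annihilates $\delta_1V\neq0$, so it is zero. \qed

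\subsection{The spaces $J_{\alpha\beta}$}

\begin{lemma}\label{nofixed}
Suppose that $X_1X_3\neq0$ and $X_1X_3X_5=0$ on $V$. Let $a,b$ be standard arcs with $|a-b|\geq3$. If $w\in J_{ab}$ satisfies $X_{a'}w=0$ whenever $|a'-a|\leq1$, then $w=0$.
\end{lemma}

\noindent\textbf{Proof.} Let $Q_b$ be the space of such vectors $w$. Consider the chain of upper arcs joining consecutive punctures outside the arc $b$. Each of its arcs is one of $a-1,a,a+1$, or is disjoint from both $a$ and $b$. Hence the half-twists along this chain fix $Q_b$ pointwise. The group they generate commutes with $X_b$, and it conjugates $s_a$ to every $s_c$ with $|c-b|\geq2$. It follows that $Q_b$ does not depend on $a$.

Given any $c$, choose $a$ at distance at least $3$ from both $b$ and $c$. Then $X_cQ_b\subset J_{ac}$, and $X_cQ_b$ is annihilated by $X_{a'}$ for $|a'-a|\leq1$. So $X_cQ_b\subset Q_c$, and $\sum_bQ_b$ is a submodule. Choosing $a\geq5$, we get $X_1X_3Q_b\subset X_1X_3X_aV=0$. The submodule is therefore proper, and hence zero. \qed

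\bigskip\noindent\textbf{Proof of Theorem~\ref{red}.} If $\delta_1\delta_4=0$, apply Lemma~\ref{descent}\,(1). Otherwise $X_1X_3\neq0$ for every twist of $V$, and Lemmas~\ref{top} and~\ref{descent}\,(2) give (1). Applying (1) to $S\otimes S$, with two arcs in $A$ and one in $A'$, we find that $X_1X_3=0$ on $S$. So (2) follows from Proposition~\ref{one}.

For (3), we may assume that $\alpha=a$ and $\beta=c$ are standard. Let $0\neq w\in J_{ac}$. This vector is not fixed by $B_A$. Indeed, if it were, it would also lie in $J_{2c}$, contrary to Lemma~\ref{nofixed}. Hence $X_{a'}w$ is a nonzero vector of $J_{a'c}$ for some standard arc $a'\subset A$. The same applies to $A'$. Doing this twice on each side, we obtain $\fb_A^2\fb_{A'}^2w\neq0$.

Now $\fb_A^2\subset\fa_A+X_1X_3\,\C B_A$, and $X_1X_3\fb_{A'}$ annihilates $V$. The same holds with $A$ and $A'$ exchanged. So every element of $\fb_A^2\fb_{A'}^2$ acts on $V$ as an element of $\fJ$, and we conclude that $\fJ w\neq0$. In particular $J_{ac}\cap W'=0$.

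The transposes of the $s_i$ make $V^*$ an irreducible $B_n$-module that also satisfies (1). By the same argument, if $f\in V^*$ and $fX_aX_c\neq0$, then $fX_aX_c\fJ\neq0$. This means that $J_{ac}=X_aX_c\fJ V=X_aX_cW$. Together with $J_{ac}\cap W'=0$, this proves (3). \qed

\bigskip
If $X_1X_3=0$, then Proposition~\ref{one} puts $V$ in case (1) of Theorem~\ref{main}. We assume from now on that assertions (1)--(3) of Theorem~\ref{red} hold.

\section{The monomial case}\label{monomial}

\begin{proposition}\label{mono}
If $S=T(u)$, then $V\cong M(u,\tau)$ for some $\tau$.
\end{proposition}

\noindent\textbf{Proof.} Take an arc $\alpha$ with endpoints $p,p'$, and a cycle around it. Inside the cycle, join $p$ and $p'$ to two roughly opposite punctures of the cycle by arcs $\beta$ and $\gamma$, so that $(\beta,\alpha,\gamma)$ is a chain. There are disjoint blocks $A\supset\beta$ and $A'\supset\gamma$ with $h$ punctures, such that $A$ contains the two arcs of the cycle adjacent to $\beta$, and $A'$ the two adjacent to $\gamma$.

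Let $\ell$ be the space of vectors in $J_{\beta\gamma}$ that are fixed by $N_\alpha$. By Lemma~\ref{stab}\,(1), it is enough to test the arcs of the cycle. Those disjoint from $\beta$ and $\gamma$ impose no condition, by Theorem~\ref{red}\,(1). The other four can be tested in $S\otimes S$, by Theorem~\ref{red}\,(3).

In $T(u)$, a half-twist exchanges the coordinate lines of its two endpoints, has square $u\neq1$ on their span, and fixes the other basis vectors. It follows that $\ell$ is a line, with image $\C\,\varepsilon_p\otimes\varepsilon_{p'}$, and that $s_\beta^2$ acts on $\ell$ as $u$.

The group $H$ of Lemma~\ref{stab}\,(2) preserves $J_{\beta\gamma}$ and normalizes $N_\alpha$. So it preserves $\ell$, and hence so does $G_\alpha$. After conjugation, we may assume that $\alpha=1$ and $\beta=2$. Then $s_1,s_2^2,s_3,\dots,s_{n-1}$ act on $\ell$ by scalars $\tau,u,1,\dots,1$. Thus $V$ is a quotient of the irreducible module $M(u,\tau)$. \qed

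\section{Factorization through the Hecke algebra}\label{hecke}

In this section and the next, $S=D(q)$. Put
\[
Y_\alpha=(s_\alpha-1)(s_\alpha+q)\,.
\]
The operators $Y_1$ and $Z$ vanish on $S$, and each of them is both a left and a right multiple of $X_1$. Therefore Theorem~\ref{red}\,(3) gives
\begin{equation}\label{rankone}
\dim J_{\alpha\beta}=1\,,\quad Y_\alpha X_\beta=0\quad(\alpha,\beta\text{ disjoint}),\qquad ZX_j=0\quad(j\geq4).
\end{equation}

\begin{proposition}\label{quad}
If $Y_1=0$, then $V\cong L(q)$, or $q\neq-1$ and $V\cong\Lambda^2D(q)$.
\end{proposition}

\noindent\textbf{Proof.} If $Z=0$, then $V\cong L(q)$ by Theorem~\ref{TL}. Otherwise take $0\neq z\in ZV\subset X_1V\cap X_2V$. Then $s_1z=s_2z=-qz$, and $s_jz=z$ for $j\geq4$ by (\ref{rankone}).

The Hecke algebra $\C B_n/(Y_1)$ is free of rank $\binom n3$ over the parabolic subalgebra generated by the $s_i$ with $i\neq3$. So $V$ is a quotient of the module of dimension $\binom n3$ induced from the above character of this subalgebra. The induced module is $\Lambda^3U(q)$. Indeed, the latter is a Hecke module by Lemma~\ref{wedge}\,(1), it has the right dimension, and it is generated by $\varepsilon_1\wedge\varepsilon_2\wedge\varepsilon_3$, which affords the same character.

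Hence $V$ is a composition factor of $\Lambda^jD(q)$ for some $j\leq3$. As $Z\neq0$, Lemma~\ref{wedge} shows that $q\neq-1$ and $V\cong\Lambda^jD(q)$. Finally, $j\geq2$ because $X_1X_3\neq0$, and $j\neq3$ because $\binom{n-2}3>n^2$. \qed

\section{The Lawrence--Krammer case}\label{LK}

It remains to consider the case $Y_1\neq0$. Put $E(\alpha)=Y_\alpha V$. By (\ref{rankone}), this space is fixed pointwise by $N_\alpha$.

\begin{proposition}\label{line}
For every chain $(\beta,\alpha,\gamma)$, the operator $X_\beta X_\gamma$ is injective on $E(\alpha)$. In particular, $\dim E(\alpha)=1$.
\end{proposition}

\noindent\textbf{Proof.} Let $E_0(\alpha)$ be the kernel of $X_\beta X_\gamma$ on $E(\alpha)$. It is preserved by $N_\alpha$ and by the group $H$ of Lemma~\ref{stab}\,(2), hence by $G_\alpha$. The group $G_\alpha$ is transitive on the chains with middle arc $\alpha$. So $E_0(\alpha)$ depends only on $\alpha$, and $gE_0(\alpha)=E_0(g\alpha)$ for all $g\in B_n$.

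\medskip\noindent\textbf{Claim 1.} \emph{If $\gamma$ is adjacent to $\alpha$ and $\beta$ is any arc disjoint from $\gamma$, then $X_\beta X_\gamma E_0(\alpha)=0$.}

\medskip
Choose a cycle around $\gamma$ that meets $\alpha$ only in the endpoint of $\alpha$ not on $\gamma$. Each arc $\beta'$ of this cycle is either disjoint from $\alpha$, or such that $(\beta',\alpha,\gamma)$ is a chain. In both cases $X_{\beta'}X_\gamma E_0(\alpha)=0$. By Lemma~\ref{stab}\,(1), the space $X_\gamma E_0(\alpha)$ is fixed by $N_\gamma$, as claimed.

\medskip\noindent\textbf{Claim 2.} \emph{$Q=\sum_{i<j}E_0(\alpha_{ij})$ is a submodule.}

\medskip
Let $\alpha=\alpha_{ij}$ and $x\in E_0(\alpha)$, and let $a$ be a standard arc. If $a$ is equal to $\alpha$ or disjoint from it, then $s_ax\in E_0(\alpha)$. Otherwise $a$ is adjacent to $\alpha$, and by (\ref{move}) one of the two vectors $s_a^{\pm1}x$ lies in $Q$. Consider
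\[
y=s_ax+(q-1)x-qs_a^{-1}x=Y_as_a^{-1}x\in E(a)\,.
\]
Choose $\gamma$ so that $(\alpha,a,\gamma)$ is a chain, and then $\beta$ so that $(\beta,a,\gamma)$ is a chain. We have $X_\gamma x=0$. Moreover, $\gamma$ is adjacent to both arcs $s_a^{\pm1}\alpha$, so $X_\beta X_\gamma s_a^{\pm1}x=0$ by Claim 1. Thus $y\in E_0(a)\subset Q$, and both vectors $s_a^{\pm1}x$ lie in $Q$.

\medskip
For every $i<j$, either one of the arcs $1$ and $3$ is disjoint from $\alpha_{ij}$, or $(1,\alpha_{ij},3)$ is a chain. Hence $X_1X_3Q=0$. So $Q\neq V$, and therefore $Q=0$. The last assertion follows from (\ref{rankone}). \qed

\begin{proposition}\label{quotient}
$V$ is a quotient of $K(q,t)$ for some $t$.
\end{proposition}

\noindent\textbf{Proof.} Let $e_{12}$ span $E(1)$, and let $\tau$ be its eigenvalue under $s_1$. Define
\[
e_{ij}=(s_{i-1}\cdots s_1)(s_{j-1}\cdots s_2)\,e_{12}\,.
\]
By (\ref{move}), this vector spans $E(\alpha_{ij})$. It is fixed by $s_a$ when $\{a,a+1\}\cap\{i,j\}=\emptyset$. We have $s_ie_{i,i+1}=\tau e_{i,i+1}$, and the two left-hand formulas in (\ref{lk}) hold by construction.

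Since $s_i^2=(1-q)s_i+q+Y_i$, the right-hand formulas hold as well, with scalars $c,c'$ defined by
\[
Y_ie_{ik}=c\,e_{i,i+1}\,,\qquad Y_ie_{ji}=c'e_{i,i+1}\,.
\]
Applying $s_k$, or $s_j$ with $j\leq i-2$, shows that these scalars do not depend on $k$ or $j$. Applying $s_1\cdots s_{n-1}$ shows that they do not depend on $i$. In particular the $e_{ij}$ span $V$, and it only remains to compute $c$ and $c'$.

Write $e,f,g$ for $e_{12},e_{13},e_{23}$. These vectors are linearly independent. Indeed, let $\beta_1,\beta_2,\beta_3$ be the disjoint lower arcs joining $1,2,3$ to $6,5,4$ respectively. By Proposition~\ref{line} and (\ref{rankone}), the operator $X_{\beta_i}X_{\beta_j}$ is nonzero on $e_{ij}$ and zero on the other two vectors. We have
\[
\begin{aligned}
s_1e&=\tau e\,,& s_1f&=g\,,& s_1g&=ce+qf+(1-q)g\,,\\
s_2g&=\tau g\,,& s_2e&=f\,,& s_2f&=qe+(1-q)f+c'g\,.
\end{aligned}
\]
Comparing the coefficients of $e$ and of $f$ in $s_1s_2s_1f=s_2s_1s_2f$, we get
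\[
\tau c=q^2c'\,,\qquad c'\bigl(c-q(q-1)\bigr)=0\,.
\]
If $c'\neq0$, then $c=q(q-1)$ and $c'=\tau(q-1)/q$, as required.

If $c'=0$, then $c=0$. The coefficient of $g$ in $s_1s_2s_1g=s_2s_1s_2g$ then gives $(1-q)(\tau-1)(\tau+q)=0$. If $(\tau-1)(\tau+q)$ were zero, $Y_1$ would annihilate every $e_{ij}$, contrary to assumption. So $q=1$, and $c,c'$ again have the required values. \qed

\begin{lemma}\label{size}
$\dim V\geq n(n-3)/2$.
\end{lemma}

\noindent\textbf{Proof.} First we show that $X_1$ has rank at least $n-2$ on $V$. Its image contains the vectors $e_{12}$ and $X_1e_{1j}$, for $3\leq j\leq n-1$. The vector $e_{12}$ is annihilated by all $X_b$ with $b\geq3$. The vector $X_1e_{1j}$ is annihilated by $X_b$ for $b>j$, but not by $X_j$, by Proposition~\ref{line}. So these $n-2$ vectors are independent.

Let $R$ be the kernel of $K(q,t)\to V$. By (\ref{lk}), each $X_a$ has rank at most $n-1$ on $K(q,t)$. It therefore has rank at most one on $R$. Hence the common kernel of $X_1,\dots,X_{n-1}$ has codimension at most $n-1$ in $R$.

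Let $x=\sum x_{\{i,j\}}e_{ij}$ belong to this common kernel. By (\ref{lk}), we have $x_{\{a,l\}}=q\,x_{\{a+1,l\}}$ for all $a$ and all $l\notin\{a,a+1\}$. So $x$ is determined by $x_{\{1,2\}}$. It follows that $\dim R\leq n$, and $\dim V\geq\binom n2-n$. \qed

\bigskip\noindent\textbf{Proof of Theorem~\ref{main}.} One-dimensional modules are twists of the trivial module. For the others, apply Theorem~\ref{red}. If $X_1X_3=0$, then Proposition~\ref{one} gives (1). If $S=T(u)$, then Proposition~\ref{mono} gives (4). If $S=D(q)$, then Proposition~\ref{quad} gives (2) when $Y_1=0$, and Proposition~\ref{quotient} and Lemma~\ref{size} give (3) when $Y_1\neq0$. \qed

\bigskip\noindent\textbf{Proof of Corollary~\ref{dims}.} All the modules in Theorem~\ref{main} have dimension at most $n(n-1)/2$. Those in (1) have dimension at most $n$, and those in (3) and (4) have dimension at least $n(n-3)/2$. The dimension of $L(q)$ is given by Theorem~\ref{TL}. For $q\neq-1$, the module $\Lambda^2D(q)$ is irreducible by Lemma~\ref{wedge}. Its dimension is $\binom{n-2}2$ if $q^n=1\neq q$, and $\binom{n-1}2>n(n-3)/2$ otherwise. \qed

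\section{Faithful representations}\label{kernels}

We prove a more precise form of Theorem~\ref{faithful}. The passage to composition factors is a standard device; compare \cite{Lon}.

\begin{theorem}\label{precise}
Let $n\geq56$, and let $V$ be a faithful $B_n$-module of dimension less than $b_n$. Then some composition factor of $V$ is a twist either of $L(q)$ with $q$ not a root of unity, or of a module in case (3) of Theorem~\ref{main}.
\end{theorem}

\noindent\textbf{Proof.} On each of the other modules in Theorem~\ref{main}, some nontrivial pure braid $\beta\in B_{n-1}$ acts as a scalar.
\begin{itemize}
\item For the trivial module, $T(u)$ and $M(u,\tau)$, take $\beta=[s_1^2,s_2^2]$.
\item For $D(q)$ and $\Lambda^2D(q)$, take a nontrivial element of the kernel of the generic Burau representation of $B_5$ \cite{Big1}.
\item For $L(q)$ with $q\neq-1$ a root of unity, take a suitable even power of $s_1$.
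\item For $L(-1)$, take $\beta=(s_1s_2)^6$. The Temperley--Lieb algebra on three strands has dimension $5$. For $q=-1$ it has irreducible modules of dimensions $1$ and $2$, so it is semisimple, and $\beta$ acts trivially on both.
\end{itemize}

Let $F$ be the free normal subgroup of the pure braid group that is the kernel of forgetting the last strand. The conjugation action of $B_{n-1}$ on $F$ is Artin's action, which is faithful (see \cite{Bir}). So $[\beta,f]\neq1$ for some $f\in F$. This element of $F$ acts trivially on the module in question, and on all its twists.

Suppose that every composition factor of $V$ is of this kind. The kernels of $F$ on the composition factors are finitely many nontrivial normal subgroups of a nonabelian free group. Their intersection is therefore a nonabelian free group. It acts unipotently on $V$, so it cannot act faithfully. \qed

\bigskip\noindent\textbf{Proof of Theorem~\ref{faithful}.} The upper bound is the theorem of Bigelow and Krammer. The modules singled out in Theorem~\ref{precise} have dimension at least $n(n-3)/2$, by Theorems~\ref{TL} and~\ref{main}. Since $b_n>n(n-1)/2$, the lower bound follows. \qed

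\end{document}
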